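\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[centering]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{setup}[thm]{Setup}
\newtheorem*{rem-plain}{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
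\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}

\title{Birational rigidity of ball quotients of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma,\Gamma'\subset\PU(n,1)$ be cocompact lattices, with arbitrary torsion and not necessarily arithmetic.
We show that if $n$ exceeds an absolute constant, then every birational map $\B^n/\Gamma\dashrightarrow\B^n/\Gamma'$ is induced by an isometry of the ball.
Hence in large dimension, a canonically polarized klt pair with standard coefficients that achieves equality in the Miyaoka--Yau inequality is determined by its function field.
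\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma\subset\PU(n,1)=\Aut(\B^n)$ be a cocompact lattice and let $X=\B^n/\Gamma$.
If $\Gamma$ is torsion-free, then $X$ is a projective manifold without rational curves.
A birational map between two such manifolds is therefore an isomorphism, and it lifts to the universal covers.
In other words, a torsion-free lattice can be recovered from its field of automorphic functions.

For lattices with torsion, this argument breaks down.
The quotient may be singular and contain rational curves, and the ball is only the \emph{orbifold} universal cover of a pair.
We work in the following setting.

\begin{setup}\label{setup}
Let $\Gamma\subset\PU(n,1)$ be any cocompact lattice, with quotient map $\pi\colon\B^n\to X=\B^n/\Gamma$ and branch divisor $\Delta=\sum\big(1-\frac1{m_i}\big)\Delta_i$.
We write $L:=\frac1{n+1}(K_X+\Delta)$, an ample $\Q$-divisor.
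\end{setup}

These pairs have a numerical characterization, due to Claudon, Graf and Guenancia.

\begin{thm}[{\cite[Thm.~A and its corollaries]{CGG}}]\label{CGG}
Let $(X,\Delta)$ be an $n$-dimensional projective klt pair with standard coefficients.
Then $(X,\Delta)$ arises from a lattice as in Setup~\ref{setup} if and only if $K_X+\Delta$ is ample and the orbifold Chern classes satisfy
\begin{equation}\label{MY}
\big(2(n+1)\,\tilde{\mathrm c}_2(X,\Delta)-n\,\tilde{\mathrm c}_1^2(X,\Delta)\big)\cdot[K_X+\Delta]^{n-2}=0.
\end{equation}
If $K_X+\Delta$ is big and nef and \eqref{MY} holds, then the canonical model of $(X,\Delta)$ arises in this way.
\end{thm}

It is natural to ask how much of this structure is visible on $X$ alone.
In low dimension, the answer is: very little.
The plane $\PP^2$ is a ball quotient in several ways.
The branch divisor can be a complete quadrilateral~\cite{DM86} or the dual Hesse arrangement, and a classification is known only under restrictions on the singularities of $\Delta$~\cite{Tan26}.
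Products of curves with arbitrary prescribed genera also occur, up to birational equivalence~\cite{Sto23}.

\subsection*{Birational rigidity}
Our main result says that this flexibility disappears in large dimension, for all lattices at once.

\begin{bigthm}[Birational rigidity]\label{A}
There is an integer $n_0$ with the following property.
Let $n\ge n_0$, let $\Gamma,\Gamma'\subset\PU(n,1)$ be cocompact lattices, and let
\[ f\colon \B^n/\Gamma\dashrightarrow\B^n/\Gamma' \]
be a birational map.
Then $f$ is induced by an element $M\in\PU(n,1)$ with $M\Gamma M\inv=\Gamma'$.
In particular, $f$ is an isomorphism and it identifies the branch divisors.
\end{bigthm}

\noindent
This is an analogue of Mostow's rigidity theorem in which the function field takes the place of the abstract group.

\begin{cor}[Fields of automorphic functions]\label{fields}
Let $n\ge n_0$.
Two cocompact lattices in $\PU(n,1)$ are conjugate if and only if their fields of automorphic functions are isomorphic over $\C$.
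In Setup~\ref{setup}, we have
\[ \Bir(X)=\Aut(X,\Delta)=N(\Gamma)/\Gamma, \]
where $N(\Gamma)$ is the normalizer of $\Gamma$ in $\PU(n,1)$.
\end{cor}

\noindent
Together with Theorem~\ref{CGG}, we obtain a uniqueness statement for the Miyaoka--Yau equality.

\begin{cor}[Uniqueness of extremal pairs]\label{pairs}
Let $(X,\Delta)$ and $(X',\Delta')$ be projective klt pairs of dimension $n\ge n_0$ with standard coefficients.
Assume that both log canonical divisors are big and nef and that both pairs satisfy~\eqref{MY}.
Then any birational map $X\dashrightarrow X'$ induces an isomorphism of pairs between the canonical models.
In particular, a variety of dimension at least $n_0$ carries at most one boundary that makes it a ball quotient.
\end{cor}

\begin{rem-plain}
The birational map is not assumed to respect the boundaries in any way.
We have not computed $n_0$, and we do not treat lattices with cusps.
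\end{rem-plain}

\subsection*{Subvarieties of small codimension}
The main obstacle to Theorem~\ref{A} is that $f$ might contract a divisor.
Such a divisor would be uniruled, and our second result rules this out.

\begin{bigthm}[Subvarieties of small codimension]\label{B}
For every integer $c\ge1$ there are constants $n_1$ and $\alpha>0$ such that in Setup~\ref{setup}, if $n\ge n_1$, then every irreducible subvariety $V\subset X$ of dimension $d\ge n-c$ is of general type.
More precisely, any resolution $\wh V\to V$ satisfies
\[ \vol(K_{\wh V})\ge(1-e^{-\alpha n})\,(d+1)^d\,L^d\cdot V. \]
\end{bigthm}

The birational type of locally symmetric varieties with torsion has mostly been studied by arithmetic means, following Tai~\cite{Tai82}; see~\cite{Ma18} for orthogonal groups.
For non-compact ball quotients attached to imaginary quadratic fields, the singularities are analyzed in~\cite{Beh12,HM26}, and general type results in even dimension are proved in~\cite{HMY25}.
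Subvarieties are treated in~\cite{Cad18,CDG22}, under positivity conditions or after passing to a subgroup of finite index.
Theorem~\ref{B} differs from these results in three respects:
\begin{itemize}
\item The lattice need not be arithmetic, and we do not pass to a subgroup.
\item There is no restriction on the orders or on the eigenvalues of the torsion elements.
\item No subvariety of the given dimension is excluded.
\end{itemize}
The last point is essential for Theorem~\ref{A}.

\subsection*{Strategy of the proof}
As in~\cite{Tai82}, only torsion elements of small age obstruct the extension of pluricanonical forms.
In Section~\ref{sec count} we group these elements into commuting clusters.
We show that tubes of a fixed size around the clusters overlap, on average over $V$, at most polynomially often in $n$.
On the other hand, the volume of $V$ in a tube grows exponentially in $n$ when the tube is widened.
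Estimates of this kind go back to Hwang--To~\cite{HT02} and Bakker--Tsimerman~\cite{BT18}.
Narrow tubes thus carry almost no volume.
In Section~\ref{sec subvar}, this allows us to prescribe singularities inside them and to construct a positively curved singular metric on $K_{\wh V}$; compare the use of such metrics in~\cite{Cad18,CDG22}.

It follows that $f$ is an isomorphism in codimension one, and that the branch divisors are bounded by a multiple of $L$ that does not depend on $n$.
The Schwarzian derivative of $f$ then has so few poles that it is killed by the vanishing theorem of Section~\ref{sec vanishing}.
This is carried out in Section~\ref{sec rigidity}.

\section{Generalities on the ball and its lattices}

\subsection{Norms and distances}
We equip $\C^{n+1}$ with the form $\la v,w\ra=-v_0\bar w_0+\sum_{i\ge1}v_i\bar w_i$ and view $\B^n$ as the set of negative lines.
A point $x\in\B^n$ is represented by a vector with $\la x,x\ra=-1$, and $\cosh\dist(x,y)=|\la x,y\ra|$.
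With $dd^c=\frac i{2\pi}\partial\bar\partial$, the invariant K\"ahler form is
\[ \om=-dd^c\log\big(-\la v,v\ra\big),\qquad v=(1,z). \]
It represents the class of $L$.
For a locally Lipschitz function $f$, we denote by $|df|$ one half of its pointwise Lipschitz constant.
If $f$ is smooth, this is the norm of $\partial f$, normalized by $|dz_i|=1$ at the origin.

Each point $x$ defines a Hermitian norm $|v|_x^2=\la v,v\ra+2|\la v,x\ra|^2$ on $\C^{n+1}$.
We write $\|\cdot\|_x$ and $\|\cdot\|_{1,x}$ for the associated operator norm and trace norm.
Let $\gamma\in\mathrm U(n,1)$ and $t=\dist(x,\gamma x)$.
In the polar decomposition $\gamma=up$ with respect to $|\cdot|_x$, the positive part $p$ has eigenvalues $e^t,e^{-t},1,\dots,1$.
Hence
\begin{equation}\label{polar}
\|\gamma^{\pm1}\|_x=e^t,\qquad \|\gamma^{\pm1}-u^{\pm1}\|_{1,x}=2\sinh t,\qquad \|\cdot\|_y\le e^{2\dist(x,y)}\|\cdot\|_x .
\end{equation}

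\begin{lem}\label{rho}
Let $e_1,\dots,e_r\in\C^{n+1}$ satisfy $\la e_i,e_j\ra=\delta_{ij}$, and let $\theta_i\in[0,1]$ be not all zero.
Then $\rho(x)=\sum\theta_i|\la x,e_i\ra|^2$ satisfies $dd^c\log\rho\ge\om$ and $|d\rho|^2\le\rho(1+\rho)$.
\end{lem}

\begin{proof}
Set $\Theta=\sum\theta_i\la\cdot,e_i\ra e_i$.
Then $\rho=\la\Theta v,v\ra/(-\la v,v\ra)$, and $\log\la\Theta v,v\ra$ is psh.
At $x$, the form $\partial\rho$ is the functional $\la\cdot,\Theta x\ra$ on $x^\perp$.
Its squared norm is $\la\Theta x,\Theta x\ra+|\la\Theta x,x\ra|^2\le\rho+\rho^2$.
\end{proof}

If all $\theta_i$ equal $1$, then $\rho=\sinh^2\dist(\cdot,F)$, where $F$ is the sub-ball orthogonal to the $e_i$.

\subsection{Elements of a cocompact lattice}
Let $\Gamma$ be as in Setup~\ref{setup}, and let $\wt\Gamma\subset\mathrm U(n,1)$ be its full preimage.
We use the following standard facts.
The group $\Gamma$ is residually finite and has finitely many conjugacy classes of finite subgroups.
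The fixed locus of a finite subgroup is a sub-ball, possibly a point, on which its stabilizer acts cocompactly.
The group $\wt\Gamma\cap\mathrm{SU}(n,1)$ is discrete.
There are no parabolic elements, so every element of $\wt\Gamma$ is diagonalizable.

The next lemma is the classical commutator argument of Frobenius and Zassenhaus.
What matters for us is that the constant does not depend on $n$.

\begin{lem}[Small elements commute]\label{commute}
Let $x\in\B^n$.
Any two elements of $Z=\{a\in\wt\Gamma:\|a-1\|_x\le\frac1{10}\}$ commute.
\end{lem}

\begin{proof}
For $a,b\in Z$, the commutator $[a,b]=aba\inv b\inv$ satisfies
\[ \|[a,b]-1\|_x\le2\|a-1\|_x\|b-1\|_x\|a\inv\|_x\|b\inv\|_x\le\tfrac14\|b-1\|_x. \]
Commutators lie in a discrete group.
So there is a smallest $k\ge2$ such that all iterated commutators of length $k$ in elements of $Z$ are trivial.
Suppose $k\ge3$, and let $w=[a,b]$ be one of length $k-1$.
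Then $a,b\in Z$, and $w$ commutes with both.
On the $\lambda$-eigenspace of $w$ we have $aba\inv=\lambda b$.
The trace of $b$ on this space is nonzero, because the eigenvalues of $b$ have positive real part.
Thus $\lambda=1$, and $w=1$ since $w$ is diagonalizable.
This contradicts the choice of $k$.
\end{proof}

For $h\in\Gamma$, let $\delta_h(x)$ be the minimum of $\|\tilde h-1\|_x$ over the lifts $\tilde h\in\wt\Gamma$.
The positive $\Gamma$-invariant function
\[ \delta(x):=\min\big\{1,\ \min_{h\ne1}\delta_h(x)\big\} \]
will play the role of the injectivity radius.

We always identify an element $g\ne1$ of finite order with its unique lift that is the identity on the linear span of $\Fix(g)$.
Then
\[ g-1=\sum_{j=1}^n(e^{2\pi i\theta_j}-1)\la\cdot,e_j\ra e_j, \]
with orthonormal vectors $e_j$ and \emph{angles} $\theta_j\in[0,1)$.
The \emph{age} of $g$ is $\sum\theta_j$.
We set
\[ \rho_g(x):=\sum_j\theta_j|\la x,e_j\ra|^2 . \]
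Since $|e^{2\pi i\theta_j}-1|\le2\pi\theta_j$ and $|e_j|_x^2=1+2|\la x,e_j\ra|^2$, we have
\begin{equation}\label{agebound}
\|g^{\pm1}-1\|_{1,x}\le2\pi\big(\operatorname{age}(g)+2\rho_g(x)\big),\qquad \cosh\dist(x,gx)\le1+2\pi\rho_g(x).
\end{equation}

\subsection{Growth of volumes}

\begin{lem}[Exponential growth]\label{growth}
Let $\Lambda\subset\Gamma$ be torsion-free, and let $Z\subset\B^n$ be a $\Lambda$-invariant analytic subset of pure dimension $d$.
Let $a<b$, and let $u,f$ be $\Lambda$-invariant functions on $\B^n$ such that:
\begin{itemize}
\item $u$ is psh with $dd^cu\ge\om$, and $u\not\equiv-\infty$ on each component of $Z$;
\item $f$ is locally Lipschitz and $\{f\le b\}/\Lambda$ is compact;
\item at the points of $\{f\ge a\}$, the function $u$ is smooth and $|df|\,|du|\le1$.
\end{itemize}
Then $v(t):=\int_{(Z\cap\{f\le t\})/\Lambda}\om^d$ satisfies $v(b)\ge e^{d(b-a)}v(a)$.
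\end{lem}

\begin{proof}
Let $a\le t<t+\eta\le b$.
Let $\chi$ be the continuous function equal to $1$ on $(-\infty,t]$, equal to $0$ on $[t+\eta,\infty)$, and affine in between.
On the smooth part of $Z$ we have $|df\wedge d^cu\wedge\om^{d-1}|\le\frac1d|df|\,|du|\,\om^d$ almost everywhere.
Stokes' theorem on a resolution of $Z/\Lambda$ gives
\[ v(t)\le\int\chi(f)\,dd^cu\wedge\om^{d-1}=-\int d\big(\chi(f)\big)\wedge d^cu\wedge\om^{d-1}\le\frac{v(t+\eta)-v(t)}{d\eta}. \]
So $v(t+\eta)\ge(1+d\eta)v(t)$.
Iterate this and let $\eta\to0$.
\end{proof}

\section{Counting elements of small age}\label{sec count}

In this section and the next, we fix an integer $c\ge1$.
Unless stated otherwise, constants depend only on $c$, and $n$ is assumed to be large in terms of $c$.
No constant depends on $\Gamma$, except for the radius $R$ below, which only serves to choose a finite cover.

\begin{setup}\label{setup2}
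Let $\cJ\subset\Gamma$ be the set of nontrivial elements of finite order whose age is less than $c+1$.
It consists of finitely many conjugacy classes.
Hence there is an $R>0$ such that for all $g\in\cJ$, the set $\{\rho_g\le1\}$ lies within distance $R$ of $\Fix(g)$.
By residual finiteness, we can choose a normal subgroup $\Gamma_0\subset\Gamma$ of finite index whose nontrivial elements move every point by more than $4R$.
Set $Y=\B^n/\Gamma_0$ and $G=\Gamma/\Gamma_0$, with quotient map $q\colon Y\to X$.

Let $W\subset Y$ be an irreducible subvariety of dimension $d\ge n-c$ whose general point has trivial stabilizer in $G$.
Let $\wt W\subset\B^n$ be its full preimage, and let $\mu$ be the probability measure on $W$ proportional to $\om^d$.
\end{setup}

No component of $\wt W$ lies in the fixed locus of a nontrivial element of $\Gamma$.
We regard $\Gamma_0$-invariant functions on $\B^n$ as functions on $Y$.
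If $\Gamma_0$ acts on a countable set $I$ with stabilizers $\Lambda_i$, and $(S_i)_{i\in I}$ is an equivariant family of closed subsets of $\B^n$, then
\begin{equation}\label{unfold}
\sum_{i\in I/\Gamma_0}\int_{(\wt W\cap S_i)/\Lambda_i}\om^d=\int_W\#\{i:x\in S_i\}\;\om^d .
\end{equation}

The number of elements of $\cJ$ fixing a given point need not be bounded in terms of $n$, so we have to group them.
Let $F=\Fix(g)$ for some $g\in\cJ$.
The pointwise stabilizer of $F$ in $\Gamma$ is a finite group, acting unitarily on $F^\perp$.
Let $A_F$ be the subgroup generated by those elements whose eigenvalues all lie within $\frac1{10}$ of $1$.
It is abelian by Lemma~\ref{commute}, applied at a point of $F$.

\begin{defi}[Clusters]
We call $g,g'\in\cJ$ equivalent if they commute, have the same fixed locus $F$, and satisfy $g\inv g'\in A_F$.
Since $A_F$ is abelian, this is an equivalence relation.
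Its classes are called \emph{clusters}.
For a cluster $\cC$ and $0<\ep\le1$, we set
\[ U_\cC(\ep):=\Big\{\min_{g\in\cC}\rho_g\le\ep\Big\},\qquad m_\ep(x):=\#\{\cC:x\in U_\cC(\ep)\}. \]
\end{defi}

Clusters are finite sets of commuting elements, and $\Gamma$ permutes them by conjugation.
The aim of this section is the following estimate.

\begin{prop}[Polynomial overlap]\label{overlap}
There are constants $\ep\in(0,\frac1{100}]$ and $K$ such that $\int_Wm_\ep\,d\mu\le n^K$.
\end{prop}

For $\ep\le\frac1{100}$, set $\cS(x)=\{g\in\cJ:\rho_g(x)\le\ep\}$.
Then $m_\ep(x)$ is the number of clusters meeting $\cS(x)$.
With $B:=2\pi(c+2)$, formulas \eqref{polar} and \eqref{agebound} show that every $g\in\cS(x)$ satisfies
\begin{equation}\label{S}
\|g^{\pm1}-1\|_{1,x}\le B,\qquad\|g^{\pm1}\|_x\le2,\qquad\dist(x,gx)\le t_\ep:=\operatorname{arcosh}(1+2\pi\ep).
\end{equation}
Its eigenvalues $\lambda_j$ also satisfy $\sum|\lambda_j-1|\le B$.

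\subsection{The thin part}

\begin{lem}[The thin part is small]\label{thin}
For all $\eta>0$, we have $\mu\{\delta\le\eta\}\le2^{n+2}(100\eta)^{d/2}$.
\end{lem}

\begin{proof}
We may assume $\eta<\frac1{100}$.
For $h\ne1$ in $\Gamma$, let $F(h)$ be its fixed locus if $h$ is elliptic, and its axis if $h$ is loxodromic.
For each such set $F$, let $\Lambda_F\subset\Gamma_0$ be its stabilizer, which acts cocompactly on $F$.
Set
\[ S_F(\eta)=\{x:\delta_h(x)\le\eta\text{ for some $h\ne1$ with }F(h)=F\}. \]
Only finitely many $h$ contribute to $S_F(\frac1{10})$, since their translation lengths are bounded.
The displacement of each of them tends to infinity with the distance to $F$.
Thus $S_F(\frac1{10})/\Lambda_F$ is compact.

Suppose $S_F(\eta)\ne\emptyset$ and let $f=\dist(\cdot,S_F(\eta))$, so that $|df|\le\frac12$.
Define $b>1$ by $e^{2b}\eta=\frac1{10}$.
Then $\{f\le b\}\subset S_F(\frac1{10})$ by~\eqref{polar}.
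We choose a $\Lambda_F$-invariant function $u$ with $dd^cu\ge\om$ as follows.
\begin{itemize}
\item If $F$ is an axis, with endpoints given by null vectors $\xi,\xi'$, take $u=\log|\la x,\xi\ra\la x,\xi'\ra|$.
Then $dd^cu=\om$ and $|du|\le1$.
\item If $F$ is a fixed locus, take $u=\log\sinh^2\dist(\cdot,F)$.
At a point $y\in F=F(h)$, the norm $\|\tilde h-1\|_y$ is the spectral radius of $\tilde h-1$.
Hence $F\subset S_F(\eta)$, and Lemma~\ref{rho} gives $|du|\le\coth1\le2$ on $\{f\ge1\}$.
\end{itemize}
Lemma~\ref{growth} with $a=1$ yields
\[ \int_{(\wt W\cap S_F(\eta))/\Lambda_F}\om^d\le(10e^2\eta)^{d/2}\int_{(\wt W\cap S_F(1/10))/\Lambda_F}\om^d . \]
By Lemma~\ref{commute}, the lifts $\tilde h$ with $\|\tilde h-1\|_x\le\frac1{10}$ have a common eigenbasis.
The set $F(h)$ is determined by the type of $h$ and by a subset of this basis.
So a point $x$ lies in at most $2^{n+2}$ of the sets $S_F(\frac1{10})$.
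We conclude by summing over $F$ and using~\eqref{unfold}.
\end{proof}

The next bound is crude, but it holds at every point, and the exponent of $\delta$ does not depend on $n$.

\begin{lem}\label{crude}
There is a constant $C$ such that $m_\ep(x)\le e^{Cn}\delta(x)^{-C}$ for all $x$ and all $\ep\le\frac1{100}$.
\end{lem}

\begin{proof}
An operator of trace norm at most $B$ is, in operator norm, within $\tau$ of an operator of rank at most $B/\tau$ and norm at most $B$.
So we can partition $\cS(x)$ into $e^{O(n)}$ parts of diameter at most $\frac1{200}$ for $\|\cdot\|_x$.
Let $\cP$ be one of them and fix $g_1\in\cP$.
For $g\in\cP$, set
\[ h_g=g_1\inv g,\qquad h'_g=gg_1\inv=g_1h_gg_1\inv,\qquad k_g=h'_gh_g\inv . \]
All $h_g$ and $h'_g$ are within $\frac1{100}$ of the identity.
By Lemma~\ref{commute}, they have a common eigenbasis $v_0,\dots,v_n$.
Write $h_gv_j=\chi_j(g)v_j$ and $h'_gv_j=\chi'_j(g)v_j$, and let $J$ be the set of indices for which the functions $\chi_j,\chi_j'\colon\cP\to\C$ differ.

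We claim that $|J|\le4B+6$.
Commuting loxodromic elements share their two null eigenlines, so $|\chi_j|\equiv1$ for all but at most two indices.
Color each of the functions that occur red or blue, at random.
Let $J'\subset J$ consist of those $j$ for which $|\chi_j|\equiv1$, $\chi_j$ is red and $\chi_j'$ is blue.
For some coloring, $|J'|\ge(|J|-2)/4$.
Now $g_1\inv v_j$ is an eigenvector of the $h_g$ with eigenvalues $\chi'_j(g)$.
For $j,l\in J'$ we have $\chi_j'\ne\chi_l$ and $|\chi_l|\equiv1$, so $\la g_1\inv v_j,v_l\ra=0$.
On the intersection of $x^\perp$ with the span of $(v_j)_{j\in J'}$, we therefore have $\la(g_1\inv-1)v,v\ra=-|v|_x^2$.
Pairing with a vector of $x^\perp$ gives the same result for $\la\cdot,\cdot\ra$ as for the scalar product at $x$.
It follows that $|J'|-1\le\|g_1\inv-1\|_{1,x}\le B$, which proves the claim.

The operators $k_g-1$ lie in the unit ball of a normed space of complex dimension $|J|$.
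If $k_g\ne k_{g'}$, then $k_g\inv k_{g'}$ is not scalar, because it has the eigenvalue $1$.
In that case $\|k_g-k_{g'}\|_x\ge\delta(x)/2$.
Hence $k_g$ takes at most $(5/\delta(x))^{2|J|}$ values.

Suppose that $k_g=k_{g'}$.
Then $a=g\inv g'=h_g\inv h_{g'}$ equals $(h'_g)\inv h'_{g'}=g_1ag_1\inv$.
So $a$ commutes with $g_1$ and with $h_g$, and therefore $g$ commutes with $g'$.
The elements of $\cP$ with a given value of $k_g$ thus have a common eigenbasis, and at most $2^{n+1}$ different fixed loci.
Two of them with the same fixed locus lie in the same cluster, because $\|a-1\|_x\le\frac1{100}$.
Multiplying the three counts proves the lemma.
\end{proof}

\subsection{The thick part}

\begin{lem}\label{thick}
For every $\eta\in(0,1)$ there are $\ep\in(0,\frac1{100}]$ and $K'$, depending only on $c$ and $\eta$, such that $\delta(x)\ge\eta$ implies $\#\cS(x)\le n^{K'}$.
\end{lem}

\begin{proof}
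All norms are taken at $x$, and we write $\cS=\cS(x)$.
Let $w\in\cS\cup\cS\cS\inv$, and let $u$ be its unitary part.
By \eqref{polar} and \eqref{S},
\begin{equation}\label{wu}
\|w^{\pm1}-u^{\pm1}\|_1\le\sigma:=2\sinh(2t_\ep),\qquad\|u-1\|_1\le4B.
\end{equation}
Note that $\sigma\to0$ as $\ep\to0$.
The proof has three steps.

\medskip\noindent\emph{Step 1: There is an $N=N(c,\eta)$ such that for small $\ep$, each $w^N$ commutes with $\cS$.}
Let $\mathcal M$ be the set of positive measures on the unit circle of mass at most $(4B)^2$ whose support has, for every $\tau>0$, at most $4B/\tau$ points in $\{|\lambda-1|>\tau\}$.
This set is weakly compact, and its elements are purely atomic.
By Dirichlet's approximation theorem, each $\nu\in\mathcal M$ admits an integer $k\ge1$ with
\[ \int|\lambda^k-1|^2\,d\nu<(\eta/4)^2 . \]
This condition is open in $\nu$.
By compactness, we can always take $k\le k_0=k_0(c,\eta)$.

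Let $g\in\cS$, with unitary part $u'$.
Let $(v_j)$ be an orthonormal eigenbasis of $u$, with eigenvalues $\lambda_j$.
The measure $\nu$ which puts mass $|(u'-1)v_j|^2$ at $\lambda_j$ for each $j$ belongs to $\mathcal M$.
Choose $k\le k_0$ accordingly.
As $u'-1$ is normal, the operators $(u'-1)(u^k-1)$ and $(u^k-1)(u'-1)$ both have squared Hilbert--Schmidt norm $\int|\lambda^k-1|^2d\nu$.
Hence $\|[u^k,u']-1\|\le\eta/2$.
If $\ep$ is small in terms of $k_0$ and $\eta$, then \eqref{wu} gives $\|[w^k,g]-1\|<\eta$.
Since $\delta(x)\ge\eta$, this commutator is a scalar $\lambda$.
From $w^kgw^{-k}=\lambda g$ and $|\tr g|\ge n+1-B>0$, we get $\lambda=1$.
So $N=k_0!$ works.

\medskip\noindent\emph{Step 2: Splitting off a part of bounded order.}
For $g\in\cS$, let $z_g$ be the $N$-th root of $g^N$ obtained by applying $e^{i\beta}\mapsto e^{i\beta/N}$, $\beta\in(-\pi,\pi]$, to the eigenvalues.
It is a polynomial in $g^N$.
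By Step~1, the $z_g$ commute with $\cS$ and with each other.
Set $g_0=gz_g\inv$, so that $g_0^N=1$.
An eigenvalue $\lambda$ of $g$ with $|\lambda-1|<2/N$ becomes the eigenvalue $1$ of $g_0$.
Hence $\rk(g_0-1)\le BN/2$.
We claim that $g_0$ takes only polynomially many values.

Let $g,g'\in\cS$, $w=g(g')\inv$ and $w_0=g_0(g_0')\inv$.
Then $\rk(w_0-1)\le r:=\lceil BN\rceil$.
The element
\[ y:=w_0^N=w^Ng^{-N}(g')^N \]
lies in $\wt\Gamma$, so it is diagonalizable.
It commutes with $g_0$ and $g_0'$.
An eigenspace of $y$ with eigenvalue $\lambda\ne1$ has some dimension $e\le r$.
The determinant of $w_0$ on it is an $N$-th root of unity, so $\lambda^e=1$.
Therefore $w_0^{N\cdot r!}=1$.
It follows that $\tr(w_0)-n-1$ lies in a finite set $T\subset\C$ depending only on $N$ and $r$, and that it vanishes only if $w_0=1$.

We now use the polynomial argument of Delsarte--Goethals--Seidel~\cite{DGS77}.
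The polynomial
\[ A\mapsto\prod_{\tau\in T\setminus\{0\}}\big(\tr(g_0A)-n-1-\tau\big) \]
in the entries of a matrix $A$ vanishes at $(g_0')\inv$ if and only if $g_0'\ne g_0$.
The polynomials attached to distinct $g_0$ are thus linearly independent.
So $g_0$ takes at most $((n+1)^2+1)^{|T|}$ values.

\medskip\noindent\emph{Step 3: Elements with the same $g_0$.}
These elements commute with each other, so we can diagonalize them simultaneously.
Let $g\ne g'$ be two of them, with eigenvalues $\lambda_j$ and $\lambda_j'$, and let $u$ be the unitary part of $w=g(g')\inv$.
We have $\|w-1\|\ge\eta$.
By~\eqref{wu}, for $\ep$ small,
\[ \sum_j|\lambda_j-\lambda_j'|^2=\tr(2-w-w\inv)\ge\tr(2-u-u\inv)-2\sigma\ge(\eta-\sigma)^2-2\sigma\ge\eta^2/4. \]
So the vectors $(\lambda_j-1)_j\in\C^{n+1}$ have $\ell^1$-norm at most $B$ and pairwise $\ell^2$-distance at least $\eta/2$.
Each of them is within $\ell^2$-distance $\sqrt{\tau B}$ of a vector with at most $B/\tau$ nonzero entries, all of modulus at most $B$.
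Taking $\tau$ small in terms of $\eta$ and $B$, we see that their number is bounded by a power of $n$ whose exponent depends only on $\eta$ and $B$.
Together with Step~2, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{overlap}]
By Lemmas~\ref{thin} and~\ref{crude}, for any $\ep\le\frac1{100}$ we have
\[ \int_{\{\delta\le2^{-j_0}\}}m_\ep\,d\mu\le\sum_{j\ge j_0}e^{Cn}\,2^{C(j+1)}\,2^{n+2}\,(100\cdot2^{-j})^{d/2}. \]
We may assume $d\ge n/2$ and $n\ge8C$.
The right-hand side is then at most $1$ for a suitable constant $j_0$.
Choose $\ep$ by Lemma~\ref{thick} with $\eta=2^{-j_0}$.
Then $\int m_\ep\,d\mu\le n^{K'}+1$.
\end{proof}

\section{Subvarieties of small codimension}\label{sec subvar}

In this section, we prove Theorem~\ref{B} and bound the branch divisor.
We fix $\ep$ as in Proposition~\ref{overlap} and set $s:=\ep/2$.

\subsection{Weights with prescribed singularities}
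Let $\cC$ be a cluster with fixed locus $F$.
Decompose $F^\perp=N_1\oplus\dots\oplus N_r$ into the joint eigenspaces of $\cC$.
Let $\theta_j(g)\in(0,1)$ be the angle of $g\in\cC$ on $N_j$, and let $a_j(x)$ be the squared norm of the projection of $x$ to $N_j$.
Thus $\rho_g=\sum\theta_j(g)a_j$.

\begin{lem}[The weight of a cluster]\label{cutoff}
There is an $\om$-psh function $\vp_\cC\le0$ on $\B^n$, depending $\Gamma$-equivariantly on $\cC$, which is finite outside $F$ and zero outside $U_\cC(s)$.
It has the following property.
If $g\in\cC$ and $0<\lambda\le1$ satisfy $a_j(x)\le\lambda^{\theta_j(g)}/2r$ for all $j$, then
\[ \vp_\cC(x)\le s\log\lambda+\log2 . \]
\end{lem}

\begin{proof}
For $b\in\R_{\ge0}^r$, write $|b|=\sum b_j$ and set
\[ \vp_b=\sum_jb_j\log\frac{a_j}{b_j}-(1+|b|)\log\frac{1+|a|}{1+|b|}, \]
where terms with $b_j=0$ are omitted.
By concavity of the logarithm, this expression is nonpositive for every $a\in\R^r_{\ge0}$.
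It vanishes for $a=b$.
Decompose $v=(1,z)$ as $v_F+\sum v_j$, with $v_F$ in the span of $F$ and $v_j\in N_j$.
Then $\la v_F,v_F\ra=(1+|a|)\la v,v\ra$, so that
\[ \vp_b-\log(-\la v,v\ra)=\sum b_j\log\la v_j,v_j\ra-(1+|b|)\log(-\la v_F,v_F\ra)+\text{const}. \]
The right-hand side is psh, hence $\vp_b$ is $\om$-psh.
Let $\vp_\cC$ be the upper semicontinuous regularization of the supremum of the $\vp_b$, taken over all $b$ with
\[ \textstyle\sum_j\theta_j(g)b_j\ge s\quad\text{for every }g\in\cC. \]
Outside $U_\cC(s)$ we may take $b=a(x)$, so $\vp_\cC=0$ there.
If $a_j(x)>0$, we may take for $b$ a large multiple of the $j$-th basis vector, so $\vp_\cC(x)>-\infty$.

The inequality $\vp_b\le0$ at $a=(\frac1r,\dots,\frac1r)$ reads
\[ \sum b_j\log\frac1{2rb_j}+(1+|b|)\log(1+|b|)\le\log2. \]
Under the stated assumption, this gives $\vp_b(x)\le\sum\theta_j(g)b_j\log\lambda+\log2\le s\log\lambda+\log2$.
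The bound is continuous in $\lambda$, so it survives regularization.
\end{proof}

To combine these weights, we use two results of Darvas--Di Nezza--Lu.
Let $\theta$ be a smooth closed semipositive $(1,1)$-form on a compact K\"ahler manifold of dimension $d$, with $\int\theta^d>0$.
For a $\theta$-psh function $u\le0$, define the \emph{loss} $\ell(u)=\int\theta^d-\int\la(\theta+dd^cu)^d\ra\ge0$, where the brackets denote the non-pluripolar product.
By \cite[Lemma~5.1 and Thm.~5.4]{DDL21}, if $\ell(u)+\ell(v)<\int\theta^d$, then $\min(u,v)$ has a largest $\theta$-psh minorant $P(u,v)\not\equiv-\infty$, and
\begin{equation}\label{diamond}
\ell\big(P(u,v)\big)\le\ell(u)+\ell(v).
\end{equation}

\begin{prop}[Existence of a global weight]\label{weight}
There is a constant $\alpha>0$ with the following property.
In Setup~\ref{setup2}, let $G_W\subset G$ be the stabilizer of $W$, and let $\wh W\to W$ be a $G_W$-equivariant projective resolution.
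Then there is a $G_W$-invariant $\om$-psh function $\psi\le0$ on $\wh W$ with
\[ \int_{\wh W}\la(\om+dd^c\psi)^d\ra\ge(1-e^{-\alpha n})\int_W\om^d, \]
such that $\psi(w)\le\vp_\cC(x)$ for every cluster $\cC$ and all $w\in\wh W$, $x\in\B^n$ with the same image in~$Y$.
\end{prop}

\begin{proof}
Let $\gamma\in\Gamma_0$, and suppose that $U_\cC(\ep)$ and $\gamma U_\cC(\ep)$ have a point $x$ in common.
For $g\in\cC$, both $g$ and $\gamma g\gamma\inv$ move $x$ by at most $2R$.
So $[\gamma,g]\in\Gamma_0$ moves $x$ by at most $4R$, and is therefore trivial.
Hence the stabilizer $\Lambda_\cC\subset\Gamma_0$ of $\cC$ centralizes $\cC$, and distinct clusters in the same $\Gamma_0$-orbit have disjoint tubes.
The sum of the functions $\vp_\cC$ over one orbit is thus $\om$-psh, and it descends to $Y$.
There are finitely many orbits.
Let $\Phi_1,\dots,\Phi_p$ be the resulting functions, pulled back to $\wh W$.
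None of them is identically $-\infty$.

Since $\vp_\cC$ vanishes outside $U_\cC(s)$, the loss of the corresponding $\Phi_i$ is at most the volume of $(\wt W\cap U_\cC(s))/\Lambda_\cC$.
Fix $g_1\in\cC$, and apply Lemma~\ref{growth} with
\[ u=\log\rho_{g_1},\qquad f=\log(1+\rho),\qquad\text{where }\rho=\min_{g\in\cC}\rho_g . \]
This is allowed, because Lemma~\ref{rho} gives $|du|^2\le(1+\rho)/\rho$ and $|df|^2\le\rho/(1+\rho)$.
Using~\eqref{unfold} and Proposition~\ref{overlap}, we get
\[ \sum_i\ell(\Phi_i)\le\Big(\frac{1+s}{1+\ep}\Big)^{d}\int_Wm_\ep\,\om^d\le\Big(\frac{1+s}{1+\ep}\Big)^{d}n^K\int_W\om^d\le e^{-\alpha n}\int_W\om^d \]
for a constant $\alpha>0$ and $n$ large.
By \eqref{diamond} and induction, $\min(0,\Phi_1,\dots,\Phi_p)$ has a largest $\om$-psh minorant $\psi$, whose loss obeys the same bound.
It is invariant because $G_W$ permutes the $\Phi_i$.
\end{proof}

\begin{cor}[Size of the branch divisor]\label{branch}
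There is an absolute integer $\kappa$ such that in Setup~\ref{setup}, for $n$ large, the $\Q$-divisor $\kappa L-\sum\Delta_i$ is big.
\end{cor}

\begin{proof}
Apply Proposition~\ref{weight} with $c=1$ and $W=Y$.
A component of $\pi\inv(\Delta_i)$ is the fixed locus of a complex reflection $g\in\cJ$ with angle $1/m_i$.
If $z$ is a local equation for it, Lemma~\ref{cutoff} gives $\psi\le sm_i\log|z|^2+O(1)$.
So the current $\om+dd^c\psi-s[q^*\sum\Delta_i]$ is positive, and $L-s\sum\Delta_i$ is pseudoeffective.
Any integer $\kappa>1/s$ will do.
\end{proof}

\subsection{Proof of Theorem~\ref{B}}
The proof is divided into three steps.

\subsection*{Step 1: Reduction to the case of trivial generic stabilizer}
Let $Z$ be an irreducible component of $\pi\inv(V)$, let $H\subset\Gamma$ be its pointwise stabilizer, and let $F=\Fix(H)$.
This is a ball of dimension at least $n-c$.
The stabilizer of $F$ acts on it through a cocompact lattice $\Gamma_F$.
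A general point of $Z$ has stabilizer exactly $H$ in $\Gamma$, hence trivial stabilizer in $\Gamma_F$.
An element of $\Gamma$ that carries one general point of $Z$ to another normalizes $H$, so it preserves $F$.
Thus the image of $Z$ in $F/\Gamma_F$ maps birationally onto $V$.
The form $\om$ restricts to the corresponding form on $F$.

After adjusting $n_1$ and $\alpha$, we may therefore assume that $V$ is not contained in the branch locus of $\pi$.
Any component $W$ of $q\inv(V)$ is then as in Setup~\ref{setup2}, and $W/G_W\to V$ is birational.

\subsection*{Step 2: A singular volume form}
Let $\psi$ be given by Proposition~\ref{weight}.
Choose a smooth dense Zariski open subset $V^\circ\subset V$ that avoids the branch locus.
We may assume that $W\to V$ is \'etale and Galois over $V^\circ$, and that both resolutions are isomorphisms there.
Then $\psi$ descends to $V^\circ$, and we set
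\[ \Psi=e^{(d+1)\psi}\,\om^d . \]
By the Gauss equation, a $d$-dimensional complex submanifold of the ball has Ricci form at most $-(d+1)\om$.
Identifying $\Psi$ with its density in local coordinates, we get
\begin{equation}\label{curv}
dd^c\log\Psi\ge(d+1)(\om+dd^c\psi)\ge0\quad\text{on }V^\circ .
\end{equation}

We claim that $\Psi$ is bounded near the general point of each prime divisor $D\subset\wh V\setminus V^\circ$.
Take a polydisc around such a point, with coordinates $(t,y)$ and $D=\{t=0\}$.
After a base change $t=\tau^m$, the map to $X$ lifts to $Y$, and hence to a holomorphic map $\phi(\tau,y)$ with values in $\B^n$.
There is a $g\in\Gamma$ with
\[ \phi(e^{2\pi i/m}\tau,y)=g\,\phi(\tau,y). \]
It fixes $\phi(0,0)$.
Choose ball coordinates centered at this point in which $g$ is diagonal, with angles $\theta_1,\dots,\theta_n$.
Then
\begin{equation}\label{puiseux}
\phi_j=t^{\theta_j}h_j(t,y)
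\end{equation}
with $h_j$ holomorphic.
In the coordinates $(t,y)$, the $d\times d$ Jacobian minor indexed by $I\subset\{1,\dots,n\}$ is therefore $O\big(|t|^{\sum_{j\in I}\theta_j-1}\big)$.
There are three cases.
\begin{itemize}
\item If $g=1$, then $\phi$ is holomorphic in $(t,y)$ and $\om^d$ is bounded.
\item If $g$ has age at least $c+1$, then $\sum_{j\in I}\theta_j\ge1$ for every $I$.
Again $\om^d$ is bounded.
\item If $g\in\cJ$, then $\om^d=O(|t|^{-2})$.
By \eqref{puiseux}, Lemma~\ref{cutoff} applies to the cluster of $g$, with $\lambda$ a large constant multiple of $|t|^2$.
Hence $e^\psi=O(|t|^{2s})$.
\end{itemize}
As $\psi\le0$, and $(d+1)s\ge1$ for $n$ large, the claim follows.

\subsection*{Step 3: Conclusion}
By Step~2, the psh functions $\log\Psi$ extend across the general points of all divisors in $\wh V\setminus V^\circ$, and then across the remaining set of codimension at least two.
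They define a singular metric on $K_{\wh V}$ with positive curvature current $T$.
The non-pluripolar mass of such a current is at most the volume of the line bundle~\cite[\S1]{BEGZ10}.
So \eqref{curv} and Proposition~\ref{weight} give
\[ \vol(K_{\wh V})\ge\int_{V^\circ}\la T^d\ra\ge\frac{(d+1)^d}{|G_W|}\,(1-e^{-\alpha n})\int_W\om^d=(1-e^{-\alpha n})(d+1)^d\,L^d\cdot V. \]
This proves Theorem~\ref{B}. \qed

\section{A vanishing theorem for Schwarzian tensors}\label{sec vanishing}

Two holomorphic projective structures on a manifold $Y$ of dimension $n\ge2$ differ by a section $S=(S^k_{ij})$ of
\[ \mathcal E_Y:=\ker\big(\Sym^2\Omega_Y\otimes T_Y\xrightarrow{\ \tr\ }\Omega_Y\big), \]
their \emph{Schwarzian derivative}.
Locally, $S$ is the trace-free part of the difference between the flat connections defined by an affine chart of each structure.
It does not depend on the charts, and it vanishes exactly when the two structures coincide; see~\cite{MM96}.

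A compact smooth ball quotient of dimension $n\ge2$ has only one projective structure, see e.g.~\cite{Kli01}.
We need a version of this fact that allows poles.
The use of a singular weight in the proof follows an idea of Demailly~\cite{Dem02}.

\begin{prop}[Vanishing with poles]\label{vanishing}
Let $Y$ be the quotient of $\B^n$ by a torsion-free cocompact lattice, $n\ge2$.
If $P$ is a divisor on $Y$ such that $\frac{n-1}{n+1}K_Y-P$ is big, then
\[ \mathrm H^0\big(Y,\mathcal E_Y\otimes\cO_Y(P)\big)=0. \]
\end{prop}

\begin{proof}
Let $S$ be a section.
We view it as a vector field $(S^k)$ with values in $\Sym^2\Omega_Y\otimes\cO_Y(P)$.
Let $h$ be a smooth metric on $\cO_Y(P)$, with Chern form $\theta_h$.
For a real $(1,1)$-form $\beta$, write $\beta(S,S)=\sum\beta_{k\bar l}(S^k,S^l)$ in a unitary frame, so that $\om(S,S)=|S|^2$.
Since $S$ is holomorphic, integration by parts gives
\[ \int_Y\Big|\sum_k\nabla_kS^k\Big|^2\om^n=\int_Y\sum_{k,l}\big([\nabla_k,\nabla_{\bar l}]S^k,S^l\big)\,\om^n. \]
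On a ball quotient, the curvature acts on a $(1,0)$-form $\xi$ by $([\nabla_k,\nabla_{\bar l}]\xi)_i=\delta_{kl}\xi_i+\delta_{il}\xi_k$.
The two lower indices of $S$ thus contribute $2|S|^2+2|\tr S|^2=2|S|^2$ to the integrand on the right.
The upper index contributes the Ricci term $-(n+1)|S|^2$, and the line bundle contributes $\theta_h(S,S)$.
Therefore
\begin{equation}\label{bochner}
0\le\int_Y\big(\theta_h-(n-1)\om\big)(S,S)\;\om^n .
\end{equation}

The class of $\om$ is $\frac1{n+1}\mathrm c_1(K_Y)$.
By Kodaira's lemma and the $dd^c$-lemma, we can choose a smooth metric $h_0$ such that
\[ (n-1)\om-\theta_{h_0}=\beta+\tfrac1k\theta_E. \]
Here $\beta$ is a K\"ahler form, $k\ge1$, and $\theta_E$ is the Chern form of a smooth metric on $\cO_Y(E)$ for an effective divisor $E=\{\sigma=0\}$.
For $\eta>0$, the metric $h=(|\sigma|^2+\eta)^{1/k}h_0$ satisfies
\[ \theta_h-(n-1)\om\le-\beta-\frac1k\cdot\frac{\eta}{|\sigma|^2+\eta}\,\theta_E . \]
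Insert this into~\eqref{bochner} and let $\eta\to0$.
Dominated convergence gives $\int_Y\beta(S,S)_{h_0}|\sigma|^{2/k}\om^n\le0$.
Hence $S=0$.
\end{proof}

\section{Birational rigidity}\label{sec rigidity}

In this section, we prove Theorem~\ref{A} and its corollaries.
Let $f\colon X\dashrightarrow X'$ be birational, with $n$ large.
Objects attached to $\Gamma'$ are denoted by a prime.
We write $\Sigma$ and $\Sigma'$ for the reduced branch divisors, and we use the smooth covers $q\colon Y\to X$ and $q'\colon Y'\to X'$ of Setup~\ref{setup2}, with $c=1$.

\subsection*{Step 1: $f$ is an isomorphism in codimension one}
Suppose that $f$ contracts a prime divisor $E\subset X$.
Extend the valuation $\operatorname{ord}_E$ from $\C(X')$ to $\C(Y')$.
This gives an exceptional divisor $\wt E$ over the manifold $Y'$, together with a generically finite dominant map $\wt E\dashrightarrow E$.
Exceptional divisors over a manifold are uniruled~\cite[Prop.~1.3]{KM98}.
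So $E$ is uniruled, which contradicts Theorem~\ref{B}.
The same applies to $f\inv$.

From now on we identify $X$ and $X'$ outside subsets of codimension at least two.
This identifies Weil divisors and linear equivalence, and $K_X=K_{X'}$.

\subsection*{Step 2: Both branch divisors are small}
Write $A\preceq A'$ if $A'-A$ is $\Q$-linearly equivalent to an effective $\Q$-divisor.
By Corollary~\ref{branch}, $\Sigma\preceq\kappa L$ and $\Sigma'\preceq\kappa L'$.
Hence
\[ (n+1)\Sigma'\preceq\kappa(K_X+\Delta')\preceq\kappa(n+1)L+\kappa\Sigma' . \]
For $n+1\ge2\kappa$, this gives $\Sigma'\preceq2\kappa L$.
Therefore
\begin{equation}\label{small}
\Sigma+\Sigma'\preceq3\kappa L .
\end{equation}

\subsection*{Step 3: The Schwarzian derivative vanishes}
Let $U$ be a common Zariski open subset of $X$ and $X'$ over which $\pi$ and $\pi'$ are unramified.
We choose it so that its complement in $X$ is the union of $\Sigma$, $\Sigma'$ and a set of codimension at least two.
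The local inverses of $\pi$ and of $\pi'$ define two projective structures on $U$.
Let $S\in\mathrm H^0(U,\mathcal E_U)$ be their Schwarzian derivative.

Let $E$ be a component of $\Sigma+\Sigma'$.
Take coordinates $(t,y)$ on $X$ at a general point of $E$, with $E=\{t=0\}$.
A chart of either structure has the form $\phi(t^{1/m},y)$, where $\phi$ is a local biholomorphism into the ball and $m\ge1$ is the ramification index of that structure along $E$.
The Jacobian matrix of $(t,y)\mapsto(t^{1/m},y)$ is $O(|t|^{1/m-1})$, and its inverse is bounded.
In the coordinates $(t,y)$, the Christoffel symbols of the flat connection of the chart are thus
\[ O(|t|^{-1})+O(|t|^{2/m-2}). \]
As $S$ is single-valued and holomorphic off $E$, it has at most a simple pole along $E$.

Above the chosen point, $q$ is given by $t=z^m$, where $m$ is now the ramification index of $\pi$.
We have $\partial_t=\frac1mz^{1-m}\partial_z$, so $q^*S$ has a pole of order at most $2m-1$ along $\{z=0\}$.
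After extending across codimension two, we obtain
\[ q^*S\in\mathrm H^0\big(Y,\mathcal E_Y\otimes\cO_Y(P)\big),\qquad P:=2q^*(\Sigma+\Sigma'). \]
By~\eqref{small}, we have $(n-1-6\kappa)\,q^*L\preceq\frac{n-1}{n+1}K_Y-P$.
The right-hand side is therefore big once $n>6\kappa+1$.
Proposition~\ref{vanishing} shows that $S=0$.

\subsection*{Step 4: $f$ comes from an isometry}
The sets $\Omega=\pi\inv(U)$ and $\Omega'=(\pi')\inv(U)$ are connected and dense in $\B^n$.
They are Galois covers of $U$, with groups $\Gamma$ and $\Gamma'$.
Choose a germ of a local isomorphism $\Omega\to\Omega'$ over $U$.
By Step~3, it is the restriction of some $M\in\mathrm{PGL}_{n+1}(\C)$.
The germ can be continued along every path in $\Omega$, with values in $\Omega'$, and each continuation is again given by $M$.
So $M(\Omega)\subset\Omega'$ and $\pi'\circ M=f\circ\pi$ on $\Omega$.
The same argument applies to $M\inv$, whence $M(\Omega)=\Omega'$.

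Taking closures, we see that $M$ preserves the ball, that is, $M\in\PU(n,1)$.
As an isomorphism of Galois covers, it conjugates $\Gamma$ to $\Gamma'$.
All lower bounds imposed on $n$ were absolute, so Theorem~\ref{A} is proved. \qed

\begin{proof}[Proof of Corollary~\ref{fields}]
The field of automorphic functions of $\Gamma$ is $\C(X)$, so the first statement is immediate from Theorem~\ref{A}.
The natural homomorphism $N(\Gamma)\to\Aut(X,\Delta)\subset\Bir(X)$ has kernel $\Gamma$.
By Theorem~\ref{A}, its image is all of $\Bir(X)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{pairs}]
By Theorem~\ref{CGG}, both canonical models are ball quotients, with the branch divisors as boundaries.
Apply Theorem~\ref{A} to the induced birational map between them.
For the last statement, apply Theorem~\ref{A} to the identity map.
\end{proof}

\end{document}
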